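\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\SLZ}[1][n]{\operatorname{SL}_{#1}(\ZZ)}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The exact spectral gap for the cohomological Laplacian of $\SLZ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta_1$ be the degree $1$ cohomological Laplacian of the Steinberg
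presentation of $\SLZ$. We show that for $n\geq 40$ the matrix
$\Delta_1-\lambda I$ is a sum of hermitian squares if and only if
$\lambda\leq n-2$, and that this statement is false for $n=3,4$. We also show
that the Kazhdan constant of $\SLZ$ for the elementary matrices is
$\sqrt{2/n}\,(1-O(1/n))$. The proofs do not use a computer.
\end{abstract}

\section{Main results}

Property $(T)$ can be expressed by positivity in the group ring. Ozawa
\cite{Oz16} did this for the Laplacian $\Delta$ in degree $0$. Bader and Nowak
\cite{BN} related the vanishing of unitary cohomology to sums of squares
decompositions of cohomological Laplacians. In degree $1$ the quantity of
interest is the supremum of those $\lambda$ for which $\Delta_1-\lambda I$ is a
sum of squares. We denote it by $\lambda_1(n)$ for the Steinberg presentation
\eqref{eq:pres} of $G=\SLZ$, which has $N=n(n-1)$ generators.

Kaluba, Mizerka and Nowak \cite{KMN} proved that $\lambda_1(3)\geq 0.32$.
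Mizerka \cite{Miz} then obtained $\lambda_1(n)\geq 0.217(n-2)$ for all
$n\geq3$, which to our knowledge is the best bound so far for $n\geq 4$. Both
results rest on semidefinite programming. We find the exact value for all but
finitely many $n$.

\begin{theorem}\label{thm:main}
Let $n\geq 40$ and let $\Delta_1$ be the cohomological Laplacian of the
Steinberg presentation of $G=\SLZ$. Then $\Delta_1-\lambda I$ is a sum of
squares in $\Mat_N(\RR G)$ if and only if $\lambda\leq n-2$.

In particular, $\pi(\Delta_1)\geq n-2$ for every unitary representation $\pi$.
The number $n-2$ lies in the spectrum of $\pi(\Delta_1)$ if and only if $\pi$
has a non-zero invariant vector.
\end{theorem}

One might expect that $\lambda_1(n)=n-2$ for every $n\geq3$. This is false.

\begin{theorem}\label{thm:small}
We have $\lambda_1(3)<0.84$ and $\lambda_1(4)<1.86$. These bounds hold for any
finite set of relators on the elementary matrices.
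\end{theorem}

Thus the constant $0.32$ of \cite{KMN} is within a factor of $3$ of the optimal
one. We do not improve the known lower bounds for $n<40$, and we do not know
whether $\lambda_1(n)=n-2$ for $5\leq n\leq 39$.

Along the way we obtain an asymptotically sharp result in degree $0$. Let
$\kappa_n$ be the Kazhdan constant of $\SLZ$ for the elementary matrices. \.Zuk
observed that $\kappa_n\leq\sqrt{2/n}$ (see \cite{Sha}), and Kassabov
\cite{Kas} showed that $n^{-1/2}$ is the right order. Kaluba, Kielak and Nowak
\cite{KKN} bounded the spectral gap of $\Delta$ below by $0.5(n-2)$ for
$n\geq6$, which asymptotically gives half of \.Zuk's bound. We remove the
remaining factor.

\begin{theorem}\label{thm:kazhdan}
For $n\geq40$ we have $\Delta^2\geq(2n-24)\Delta$ in every unitary
representation of $\SLZ$, and
\[
\sqrt{\frac{2n-24}{n(n-1)}}\leq\kappa_n\leq\sqrt{\frac2n}.
\]
\end{theorem}

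Our approach starts from a Bochner-type formula. It separates from $\Delta_1$
the term $(n-2)I$, some positive terms, and three cross terms. Each cross term
is then estimated inside a Heisenberg subgroup of $G$, by means of one operator
inequality with sharp leading coefficient. The grouping of pairs of generators
by their common indices comes from \cite{KKN}, and the cancellation for
commuting pairs in degree $1$ was used in \cite{Miz}. The idea of bounding
$\Delta^2$ through inequalities in higher-dimensional Heisenberg groups is due
to Ozawa \cite{Oz22}, who obtained such an inequality with unspecified
constants. We prove ours with a weighted Schur test, a standard tool for
discrete Hardy inequalities.

Section~\ref{sec:fox} fixes the presentation and proves the Bochner-type
formula. Section~\ref{sec:heis} contains the Heisenberg inequalities. In
Section~\ref{sec:sos} we estimate the spectra of $\Delta$ and $\Delta_1$ and
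pass to sums of squares, which gives Theorems~\ref{thm:kazhdan}
and~\ref{thm:main}. We end with the proof of Theorem~\ref{thm:small}.

\section{Fox calculus and a Bochner-type formula}\label{sec:fox}

For a finite presentation $G=\langle S\mid R\rangle$ put
\[
d_0=[1-s]_{s\in S},\qquad
d_1=\Big[\frac{\partial r}{\partial s}\Big]_{r\in R,\,s\in S},\qquad
\Delta=d_0^*d_0,\qquad \Delta_1=d_0d_0^*+d_1^*d_1 .
\]
Here $d_0$ is a column and $\partial/\partial s$ is the Fox derivative, so that
$d_1d_0=0$. A matrix in $\Mat_k(\RR G)$ is a \emph{sum of squares} if it is a
finite sum of matrices $M_i^*M_i$ with $M_i\in\Mat_k(\RR G)$. When a unitary
representation on $\mathcal H$ is fixed, we omit it from the notation.

\subsection{Steinberg presentation of $\SLZ$}

Let $S$ consist of the elementary matrices $E_{ij}$, $i\neq j$, and write
$[g,h]=ghg^{-1}h^{-1}$. As in \cite{Miz}, we present $G=\SLZ$ by the relators
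\begin{equation}\label{eq:pres}
\begin{gathered}
{}[E_{ij},E_{kl}]\quad\big((i,j)\neq(k,l),\ j\neq k,\ i\neq l\big),\\
[E_{ij},E_{jk}]E_{ik}^{-1}\quad(i,j,k\text{ distinct}),\qquad
r=(E_{12}E_{21}^{-1}E_{12})^4 .
\end{gathered}
\end{equation}
Each commuting pair of generators occurs in both orders. Let $J$ be $d_1$ with
the row $J_r$ of the relator $r$ removed, and set
\[
\Delta_1'=d_0d_0^*+J^*J,\qquad\text{so that}\qquad
\Delta_1=\Delta_1'+J_r^*J_r .
\]
For distinct $i,j,k$ we always write
\[
x=E_{ij},\qquad y=E_{jk},\qquad z=E_{ik}.
\]
If $c=(c_s)\in\mathcal H^S$, then the coordinates of $Jc$ at the relators
$[s,t]$ and $[x,y]z^{-1}$ are, respectively,
\begin{equation}\label{eq:rows}
(1-t)c_s-(1-s)c_t\qquad\text{and}\qquad(1-zy)c_x+(x-z)c_y-c_z .
\end{equation}
In the trivial representation these become $0$ and $-c_z$. Hence there
$\Delta_1'=(n-2)I$. Since $J_r^*J_r$ then has rank one, $n-2$ is an eigenvalue
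of $\Delta_1$ in the trivial representation.

\subsection{The quadratic form of the Laplacian}

Fix a unitary representation and $c\in\mathcal H^S$, and write $c_{ij}$ for
$c_{E_{ij}}$. Let $n\geq4$ and let $\EE$ denote the average over tuples of
distinct indices. Define
\begin{gather*}
A=\EE\|(1-E_{ik})c_{ij}\|^2,\qquad B=\EE\|(1-E_{kj})c_{ij}\|^2,\\
O=\EE\|(1-E_{kl})c_{ij}\|^2,\\
A'=\EE\|(1-zy)c_x\|^2,\qquad B'=\EE\|(x-z)c_y\|^2,
\end{gather*}
and the cross terms
\begin{gather*}
K_1=\EE|\ip{(1-z^{-1})c_x}{c_y}|,\qquad K_2=\EE|\ip{(1-zy)c_x}{c_z}|,\\
K_3=\EE|\ip{(x-z)c_y}{c_z}|.
\end{gather*}

\begin{proposition}\label{prop:bochner}
With $m=n(n-1)(n-2)$ we have
\begin{multline*}
2\|d_0^*c\|^2+\|Jc\|^2\geq(n-2)\|c\|^2\\
+m\big(A+B+A'+B'+2(n-3)O-2K_1-2K_2-2K_3\big).
\end{multline*}
\end{proposition}

\begin{proof}
Put $b_s=(1-s)^*c_s$. Let $\sigma_0,\sigma_1,\sigma_2,\sigma_3$ be the sums of
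$\re\ip{b_s}{b_t}$ over the following ordered pairs $(s,t)$:
\begin{itemize}
\item $\sigma_0$: $t$ is equal to $s$ or to its transpose;
\item $\sigma_1$: $s\neq t$ have the same first or the same second index;
\item $\sigma_2$: $s$ and $t$ have no common index;
\item $\sigma_3$: $(s,t)=(E_{ij},E_{jk})$ with $i,j,k$ distinct.
\end{itemize}
Then $\|d_0^*c\|^2=\sigma_0+\sigma_1+\sigma_2+2\sigma_3$.

For commuting $s,t$ we have $\ip{(1-t)c_s}{(1-s)c_t}=\ip{b_s}{b_t}$. It follows
that $\sigma_1\leq m(A+B)$. By \eqref{eq:rows} it also follows that the
relators $[s,t]$ contribute to $\|Jc\|^2$ exactly
\[
2m\big(A+B+(n-3)O\big)-2\sigma_1-2\sigma_2 .
\]
The relation $yx^{-1}=zx^{-1}y$ gives
\[
(x-z)^*(1-zy)+(1-y)(1-x)^*=1-z^{-1},
\]
and so
\[
\ip{(1-zy)c_x}{(x-z)c_y}=\ip{(1-z^{-1})c_x}{c_y}-\ip{b_x}{b_y}.
\]
Expanding the squared norm of the second vector in \eqref{eq:rows}, we see that
the relators $[x,y]z^{-1}$ contribute at least
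\[
(n-2)\|c\|^2+m(A'+B'-2K_1-2K_2-2K_3)-2\sigma_3 .
\]
We add these two contributions to $2\|d_0^*c\|^2$. The result exceeds the
claimed bound by $m(A+B)+2\sigma_0+2\sigma_3$. This quantity is non-negative,
because $\sigma_1\leq m(A+B)$ and
\[
2\sigma_0+\sigma_1+2\sigma_3
=\sum_j\Big\|\sum_{k\neq j}(b_{E_{jk}}+b_{E_{kj}})\Big\|^2\geq0.\qedhere
\]
\end{proof}

\section{Positivity in Heisenberg groups}\label{sec:heis}

\begin{definition}
A \emph{Heisenberg system} of length $L$ consists of unitary operators
$p_1,\dots,p_L$, $q_1,\dots,q_L$, $\zeta$ such that $p_lq_l=\zeta q_lp_l$ for
every $l$ and all other pairs commute. We put
\begin{gather*}
X_l=2-p_l-p_l^*,\qquad Y_l=2-q_l-q_l^*,\qquad Z=2-\zeta-\zeta^*,\\
X=\sum_lX_l,\qquad Y=\sum_lY_l .
\end{gather*}
\end{definition}

Throughout this section $L\geq37$, $\vartheta\in[\frac12,1]$ and
$\alpha=2-\vartheta$.

\subsection{A scalar inequality}

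The commuting unitaries $\zeta=e^{i\theta}$ and $p_l=e^{it_l}$ have a joint
functional calculus. So we regard $Z=2-2\cos\theta$ and $X_l=2-2\cos t_l$ as
functions on a torus, with values in $[0,4]$. Put
\[
F=\frac1L\sum_l\cos t_l=1-\frac X{2L}.
\]
For each of the $2L$ symbols $e=(l,\pm)$, let $f^e$ be the function obtained
from $f$ by replacing $t_l$ with $t_l\pm\theta$. Define
\begin{gather*}
\delta_e=X_l^e-X_l=Z\cos t_l\pm2\sin t_l\sin\theta,\qquad
\gamma_l=\frac{4L}{X-X_l+16},\\
g_e=\gamma_l\delta_e,\qquad w_e=X+\alpha Z+\vartheta\delta_e .
\end{gather*}

\begin{lemma}\label{lem:scalar}
At every point of the torus,
\[
\sum_e\Big(w_e+g_e-\sqrt{w_e^2+g_e^2}\Big)\geq(4LF-16-4\vartheta^2)Z .
\]
\end{lemma}

\begin{proof}
Both sides vanish if $Z=0$, so let $Z>0$. Bars and $\Var$ denote the mean and
the variance over $e$. Since $4\sin^2\theta=Z(4-Z)$, we have $\bar\delta=ZF$,
$\delta_e^2\leq4Z$ and
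\begin{equation}\label{eq:vardelta}
\begin{split}
\Var\delta&=Z^2\big(\overline{\cos^2t_l}-F^2\big)
+Z(4-Z)\,\overline{\sin^2t_l}\\
&\leq4Z(1-F^2)=\frac{2ZX}L(1+F).
\end{split}
\end{equation}

\emph{Step 1: reduction.} Let $R=\bar w^2+\bar g^2+\Var g$. We have
$\sqrt R\geq\bar w\geq X$ and $\Var\delta\leq4ZX/L$. By the Cauchy--Schwarz
inequality, the mean of $\sqrt{w_e^2+g_e^2}$ is therefore at most
\[
\sqrt{R+\vartheta^2\Var\delta}\leq\sqrt R+2\vartheta^2Z/L .
\]
Put
\[
\beta=2F-\frac8L,\qquad
H=\frac{\bar g}Z-\beta=\frac1L\sum_l\gamma_l\cos t_l-\beta,\qquad U=X+16 .
\]
It is enough to prove $\sqrt R\leq\bar w+ZH$. On squaring, we see that this
holds if $H\geq0$ and
\[
2(\bar w-Z\beta)H\geq Z\beta^2+Z^{-1}\Var g .
\]
As $\alpha\geq1$, we have
$\bar w-Z\beta=X+\alpha Z(1-F)+8Z/L\geq X+ZU/(2L)$. So it suffices to show that
$H\geq0$ and
\begin{equation}\label{eq:goal}
2XH-\frac{\Var g}Z+Z\Big(\frac{UH}L-\beta^2\Big)\geq0 .
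\end{equation}

\emph{Step 2: the terms of \eqref{eq:goal}.} Put $\gamma=4L/U$, $\xi=\gamma-2$
and $V=\max(16,U-4)$. Then $U-X_l\geq V\geq\max(X,\frac45U)$, and
\[
0\leq\gamma_l-\gamma=\frac{\gamma X_l}{U-X_l}\leq\frac{\gamma X_l}V,
\qquad LF=\frac{U\xi}4+8 .
\]
It follows that
\begin{equation}\label{eq:H}
LH\geq LF\xi+8-\frac{\gamma X}V=\frac U4\xi^2+8\xi+8-\frac{\gamma X}V .
\end{equation}
Also $L^2\beta^2/U=\frac U4\xi^2+8\xi+64/U$, and $64/U\leq8$. Hence
\begin{equation}\label{eq:beta}
\frac{UH}L-\beta^2\geq-\frac{U\gamma X}{L^2V}=-\frac{4X}{LV}\geq-\frac{5X}{LU}.
\end{equation}
Next write $g_e=\gamma\delta_e+(\gamma_l-\gamma)\delta_e$. The mean square of
the second summand is at most $16\gamma^2ZX/(LV^2)$, since $X_l^2\leq4X_l$. By
\eqref{eq:vardelta} and the triangle inequality for the standard deviation,
\[
\frac{\Var g}Z\leq\frac{2X}L\,\omega,\qquad\text{where}\quad
\omega=\gamma^2\Big(\sqrt{1+F}+\frac{\sqrt8}V\Big)^2 .
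\]
In view of \eqref{eq:beta} and $Z\leq4$, both \eqref{eq:goal} and $H\geq0$ will
follow from
\begin{equation}\label{eq:last}
LH-\omega-\frac{10}U\geq0 .
\end{equation}

\emph{Step 3: proof of \eqref{eq:last}.} We have $1+F\leq2$ and
$\frac8V(1+\frac1V)\leq\frac{11}U$. Therefore
\[
\omega\leq\gamma^2(1+F)+\frac{11\gamma^2}U
=2\gamma^2-2\gamma+\frac{32\gamma+11\gamma^2}U .
\]
Combine this with \eqref{eq:H} and $X\leq V$. The left side of \eqref{eq:last}
is at least
\[
\Big(\frac U4-2-\frac{11}U\Big)\xi^2+\Big(1-\frac{76}U\Big)\xi+2-\frac{118}U .
\]
Multiplied by $U$, this expression becomes
\[
\Phi=\Big(\frac14-\frac2U-\frac{11}{U^2}\Big)\eta^2
+\Big(1-\frac{76}U\Big)\eta+2U-118,\qquad \eta=U\xi=4L-2U .
\]
If $U\geq74$, then $\Phi\geq\eta^2/5-|\eta|+30>0$. If $16\leq U\leq74$, then
$\eta\geq148-2U\geq0$. In this case $76-U\leq\eta/2+2$ and
$2U-118\geq30-\eta$, so
\[
\Phi\geq\frac{21}{256}\eta^2-\frac{\eta(\eta/2+2)}{16}+30-\eta
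=\frac{13}{256}\eta^2-\frac98\eta+30>0.\qedhere
\]
\end{proof}

\subsection{Operator inequalities}

\begin{proposition}\label{prop:heis}
Every Heisenberg system of length $L\geq37$ satisfies
\[
\sum_{l\neq l'}X_lY_{l'}+\vartheta\sum_l(X_lY_l+Y_lX_l)+\alpha Z(X+Y)
\geq(2\alpha L-16-4\vartheta^2)Z .
\]
\end{proposition}

\begin{proof}
Denote the left side by $\mathcal K$. For $e=(l,\pm)$ put $q_e=q_l^{\pm1}$ and
$\bar e=(l,\mp)$. Then $q_e^*f=f^eq_e^*$ for every continuous function $f$ on
the torus. Summing over the two signs, we have
\[
Y_l=\sum_\pm(1-q_e^*),\qquad
Y_lX_l=\sum_\pm\big(X_l^e(1-q_e^*)-\delta_e\big).
\]
With $W_e=X-X_l+\vartheta(X_l+X_l^e)+\alpha Z\geq0$ we get
\begin{equation}\label{eq:K}
\begin{split}
\mathcal K&=\sum_eW_e(1-q_e^*)-\vartheta\sum_e\delta_e+\alpha ZX\\
&=\sum_eW_e(1-q_e^*)+(2\alpha L-4LF)Z .
\end{split}
\end{equation}
Let $\rho_e=\sqrt{W_e^2+g_e^2}-g_e\geq0$. We have $(W_{\bar e})^e=W_e$. We also
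have $(g_{\bar e})^e=-g_e$, because $\gamma_l$ does not depend on $t_l$.
Consequently $\rho_e\cdot(\rho_{\bar e})^e=W_e^2$, and
$W_eq_e^*=\rho_e^{1/2}q_e^*\rho_{\bar e}^{1/2}$. For every vector $u$ this
gives
\[
|\ip{W_eq_e^*u}{u}|\leq\tfrac12\ip{(\rho_e+\rho_{\bar e})u}{u}.
\]
Thus $\sum_eW_e(1-q_e^*)\geq\sum_e(W_e-\rho_e)$. Finally,
$W_e-w_e=(2\vartheta-1)X_l\geq0$, and the function
$W\mapsto W-\sqrt{W^2+g^2}$ is non-decreasing. Lemma~\ref{lem:scalar} therefore
gives $\sum_e(W_e-\rho_e)\geq(4LF-16-4\vartheta^2)Z$. Substitute this into
\eqref{eq:K}.
\end{proof}

\begin{corollary}\label{cor:bilinear}
For a Heisenberg system of length $37$ and all vectors $u,v$,
\[
94\,|\ip{(1-\zeta)u}{v}|^2\leq
\ip{(Y+\tfrac32Z)u}{u}\,\ip{(X+\tfrac32Z)v}{v}.
\]
\end{corollary}

\begin{proof}
Let $\varepsilon>0$, $P=X+\frac32Z+\varepsilon$ and $Q=Y+\frac32Z$.
Proposition~\ref{prop:heis} with $\vartheta=\frac12$ gives
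$\frac12(PQ+QP)\geq94Z$. So the numerical range of $QP-94Z$ lies in the closed
right half-plane, and hence so does its spectrum. As $Z$ is central, this
operator is similar to the self-adjoint operator $P^{1/2}QP^{1/2}-94Z$. The
latter is therefore positive, that is, $Q\geq94ZP^{-1}$. Now
\[
94\,|\ip{(1-\zeta)u}{v}|^2\leq94\ip{ZP^{-1}u}{u}\ip{Pv}{v}
\leq\ip{Qu}{u}\ip{Pv}{v},
\]
and we let $\varepsilon\to0$.
\end{proof}

We also need a weak form of an estimate of Boca and Zaharescu \cite{BZ} (see
also \cite{Oz22}), for which there is a direct proof.

\begin{lemma}\label{lem:BZ}
We have $Z\leq4(X_l+Y_l)$ for every $l$.
\end{lemma}

\begin{proof}
Let $a=1-p_l$, $b=1-q_l$ and $\mu=(1-\zeta)/2$. Using
$q_lp_l^*=\zeta p_l^*q_l$, we compute
\[
(a+\mu b)^*(a+\mu b)+(a+\mu^*b)(a+\mu^*b)^*=(2+Z/2)X_l+ZY_l-Z .
\]
The left side is positive, and $Z\leq4$.
\end{proof}

\section{Spectral gaps and sums of squares}\label{sec:sos}

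We assume $n\geq40$ until Section~\ref{sec:small}.

\subsection{The Laplacian in degree zero}

\begin{proof}[Proof of Theorem~\ref{thm:kazhdan}]
Write $\Delta=\sum_{i\neq j}\Delta_{ij}$, where
$\Delta_{ij}=2-E_{ij}-E_{ij}^{-1}$. For $i\neq k$ the elements $p_l=E_{il}$,
$q_l=E_{lk}$ ($l\neq i,k$) and $\zeta=E_{ik}$ form a Heisenberg system of
length $n-2$. Let $\mathcal K_{ik}$ be the left side of
Proposition~\ref{prop:heis} for this system, with $\vartheta=\alpha=1$. Sorting
the ordered pairs of generators as in the proof of
Proposition~\ref{prop:bochner}, we obtain
\[
\Delta^2=\sum_{i<j}(\Delta_{ij}+\Delta_{ji})^2+\sum_{i\neq k}\mathcal K_{ik}
\geq\sum_{i\neq k}\big(2(n-2)-20\big)\Delta_{ik}=(2n-24)\Delta .
\]
If there are no non-zero invariant vectors, then $\Delta$ is injective, and so
$\Delta\geq2n-24$. Every unit vector $v$ then satisfies
$\sum_{s\in S}\|v-sv\|^2\geq2n-24$, which gives the lower bound for $\kappa_n$.
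For \.Zuk's upper bound, take $v=n^{-1/2}\sum_i\delta_{e_i}$ in
$\ell^2(\ZZ^n\setminus\{0\})$. It satisfies $\|v-sv\|^2=2/n$ for all $s\in S$.
\end{proof}

\subsection{The computation}

\begin{proposition}\label{prop:form}
There is $\varepsilon>0$, depending only on $n$, such that in every unitary
representation and for every $c\in\mathcal H^S$,
\[
2\|d_0^*c\|^2+\|Jc\|^2\geq(n-2)\|c\|^2
+\varepsilon\sum_{s\in S}\ip{\Delta c_s}{c_s}.
\]
\end{proposition}

\begin{proof}
Fix distinct $i,j,k$, and let $l$ run over a set of $37$ other indices. Each
row of the following table gives a Heisenberg system and two vectors.
\[
\begin{array}{c|ccc|cc}
 &p_l&q_l&\zeta&u&v\\ \hline
K_1&E_{il}&E_{lk}&z&c_x&zc_y\\
K_2&E_{il}E_{jl}&E_{lk}&zy&c_x&c_z\\
K_3&E_{lj}E_{lk}^{-1}&E_{il}&x^{-1}z&c_y&x^{-1}c_z
\end{array}
\]
In each row the average of $|\ip{(1-\zeta)u}{v}|$ is the indicated cross term.
The factors $z$ and $x^{-1}$ in the last column commute with the respective
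systems. We apply Corollary~\ref{cor:bilinear}, average over $i,j,k$ and over
the set of $37$ indices, and use the Cauchy--Schwarz inequality. The first row
gives
\[
94K_1^2\leq(37O+\tfrac32A)(37O+\tfrac32B).
\]
In the other two rows we first use Lemma~\ref{lem:BZ}, in the form
\[
X+\tfrac32Z\leq\tfrac{43}{37}X+\tfrac6{37}Y .
\]
In the second row the average of $\ip{Y_lv}{v}$ is $B$, and
\[
\ip{X_lv}{v}\leq\tfrac{12}{11}\|(1-E_{il})c_{ik}\|^2+12\|(1-E_{jl})c_{ik}\|^2 ,
\]
where the right side has average $\frac{12}{11}A+12O$. In the third row the
average of $\ip{Y_lv}{v}$ is $A$, and
\[
\ip{X_lv}{v}\leq\tfrac{12}{11}\|(1-E_{lk})c_{ik}\|^2+12\|(1-E_{lj})c_{ik}\|^2 ,
\]
where the right side has average $\frac{12}{11}B+12O$. Hence
\begin{align*}
94K_2^2&\leq(37O+\tfrac32A')\big(\tfrac{516}{11}A+6B+516\,O\big),\\
94K_3^2&\leq(37O+\tfrac32B')\big(\tfrac{516}{11}B+6A+516\,O\big).
\end{align*}
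We now use $2\sqrt{ab/94}\leq\tau a+b/(94\tau)$. For $K_1$ we take
$\tau=1/\sqrt{94}$. For $K_2$ and $K_3$ we take a fixed $\tau<\frac23$ close to
$\frac23$. At $\tau=\frac23$ the resulting coefficients satisfy the strict
inequalities
\[
\tfrac3{188}\cdot\tfrac{516}{11}<0.7486,\qquad
\tfrac3{188}\cdot6<0.0958,\qquad
\tfrac{74}3+\tfrac3{188}\cdot516<32.91 .
\]
For $\tau$ close enough to $\frac23$ we therefore obtain
\begin{align*}
2K_1&\leq0.155A+0.155B+7.64\,O,\\
2K_2&\leq\tfrac32\tau A'+0.7486A+0.0958B+32.91\,O,\\
2K_3&\leq\tfrac32\tau B'+0.7486B+0.0958A+32.91\,O .
\end{align*}
Their sum is
\[
2(K_1+K_2+K_3)\leq0.9994(A+B)+\tfrac32\tau(A'+B')+73.46\,O .
\]
Since $2(n-3)\geq74$, Proposition~\ref{prop:bochner} shows that
$2\|d_0^*c\|^2+\|Jc\|^2-(n-2)\|c\|^2$ is at least a fixed positive multiple of
$A+B+A'+B'$.

Up to a factor depending on $n$, this last sum bounds $\|(1-g)c_{ij}\|^2$ for
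\[
g=E_{ik},\quad E_{kj},\quad E_{ik}E_{jk},\quad E_{ki}^{-1}E_{kj}
\qquad(k\neq i,j).
\]
For fixed $i,j$ these elements generate $G$. By the triangle inequality,
$\sum_s\ip{\Delta c_s}{c_s}$ is at most a constant times $A+B+A'+B'$.
\end{proof}

\begin{corollary}\label{cor:gap}
There is $\varepsilon_0>0$ such that $\Delta_1'\geq n-2+\varepsilon_0$ in every
unitary representation without non-zero invariant vectors.
\end{corollary}

\begin{proof}
Since $Jd_0=0$, the operator $\Delta_1'$ preserves the decomposition
$\mathcal H^S=\overline{\im d_0}\oplus\ker d_0^*$. On the first summand,
Theorem~\ref{thm:kazhdan} gives
\[
\ip{\Delta_1'd_0v}{d_0v}=\ip{\Delta^2v}{v}\geq(2n-24)\|d_0v\|^2 ,
\]
and $2n-24>n-2$. For $c\in\ker d_0^*$, Proposition~\ref{prop:form} and
$\Delta\geq2n-24$ give
\[
\ip{\Delta_1'c}{c}=\|Jc\|^2\geq\big(n-2+\varepsilon(2n-24)\big)\|c\|^2.\qedhere
\]
\end{proof}

\subsection{The sum of squares decomposition}

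We use the following case of the archimedean Positivstellensatz \cite{Sch}; see
also \cite{BN}.
\begin{quote}
\emph{If $M=M^*\in\Mat_k(\RR G)$ and there is $\varepsilon>0$ such that
$\pi(M)\geq\varepsilon$ for all unitary representations $\pi$, then $M$ is a
sum of squares.}
\end{quote}
The archimedean hypothesis, namely that the identity is an order unit, is
verified in \cite[Section 3]{KMN}. This statement applies directly to
$\Delta_1-\lambda I$ for $\lambda<n-2$. The endpoint needs one more step.

\begin{proposition}\label{prop:sos}
The matrix $M=\Delta_1'-(n-2)I$ is a sum of squares.
\end{proposition}

\begin{proof}
The matrix $M$ vanishes in the trivial representation, so its entries lie in
the augmentation ideal $\mathcal I$. As $G$ is perfect,
\[
\mathcal I=\mathcal I^2=\sum_{s,t\in S}(1-s)^*\,\RR G\,(1-t).
\]
Let $D$ and $\tilde J$ be the block diagonal matrices with $N$ copies of $d_0$
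and of $J$, respectively. Then $M=D^*M'D$ for some $M'\in\Mat_{N^2}(\RR G)$,
and we may take $M'$ to be self-adjoint. Since $\tilde JD=0$, we have
\begin{equation}\label{eq:factor}
M=D^*(M'+T\tilde J^*\tilde J)D\qquad\text{for every }T>0 .
\end{equation}

Take any unitary representation and split off its invariant vectors.
Corollary~\ref{cor:gap} and $\Delta\leq4N$ give $M\geq\varepsilon_1D^*D$, where
$\varepsilon_1=\varepsilon_0/(4N)$. In particular $\Delta_1'\geq n-2$. Write
$h\in\mathcal H^{N^2}$ as $h_0+h_1$, with $h_0\in\overline{\im D}$ and
$h_1\in\ker D^*$. Then
\[
\ip{M'h_0}{h_0}\geq\varepsilon_1\|h_0\|^2,\qquad
\|\tilde Jh\|^2=\|\tilde Jh_1\|^2\geq(n-2)\|h_1\|^2 .
\]
Let $C$ be the sum of the $\ell_1$-norms of the entries of $M'$. It bounds the
norm of $M'$ in every representation, so
\[
\ip{(M'+T\tilde J^*\tilde J)h}{h}\geq
\varepsilon_1\|h_0\|^2-2C\|h_0\|\|h_1\|+\big(T(n-2)-C\big)\|h_1\|^2 .
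\]
For a large $T$, independent of the representation, this is at least
$\frac12\varepsilon_1\|h\|^2$. The Positivstellensatz now gives
$M'+T\tilde J^*\tilde J=\sum_iM_i^*M_i$. By \eqref{eq:factor},
$M=\sum_i(M_iD)^*(M_iD)$. Cutting each $M_iD$ into $N$ square blocks yields a
decomposition in $\Mat_N(\RR G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\lambda\leq n-2$ the matrix
\[
\Delta_1-\lambda I=M+J_r^*J_r+(n-2-\lambda)I
\]
is a sum of squares by Proposition~\ref{prop:sos}. If $\pi$ has a non-zero
invariant vector, then $n-2$ is an eigenvalue of $\pi(\Delta_1)$, as we saw in
Section~\ref{sec:fox}. This excludes $\lambda>n-2$. If $\pi$ has no such
vector, then $\pi(\Delta_1)\geq n-2+\varepsilon_0$ by Corollary~\ref{cor:gap}.
\end{proof}

\begin{remark}\normalfont
Suppose that each commuting pair is listed only once in \eqref{eq:pres}. In the
proof of Proposition~\ref{prop:bochner} the terms $\sigma_1,\sigma_2,\sigma_3$
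then cancel in $\|d_0^*c\|^2+\|Jc\|^2$, and $\sigma_0\geq0$. So this form
satisfies the same bound with $(n-3)O$ in place of $2(n-3)O$.
Theorem~\ref{thm:main} then holds for $n\geq77$, with the same proof.
\end{remark}

\subsection{Small rank}\label{sec:small}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $n\geq3$ and let $G$ act on $L^2(\RR^n)$. A function fixed by $E_{12}$ is
periodic on almost every line parallel to the first axis, so it is zero. Hence
$\Delta$ is injective. If $\Delta_1\geq\lambda$, then
$\Delta^2=d_0^*\Delta_1d_0\geq\lambda\Delta$, whatever the relators are, and so
$\Delta\geq\lambda$. It remains to bound the bottom of the spectrum of
$\Delta$.

Let $\varphi=(1+\sqrt5)/2$. Each $E_{ij}$ has the form $k_1ak_2$, with
$k_1,k_2$ orthogonal and
$a=\operatorname{diag}(\varphi,\varphi^{-1},1,\dots,1)$. Let $f(x)=h(|x|)$ be a
smooth radial function with compact support in $\RR^n\setminus\{0\}$. Then
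\[
\|f-E_{ij}f\|=\|f-af\|\leq\log\varphi\cdot\|(x_1\partial_1-x_2\partial_2)f\| .
\]
The mean of $(x_1^2-x_2^2)^2$ over the unit sphere is $4/(n(n+2))$. Therefore
\[
\frac{\|(x_1\partial_1-x_2\partial_2)f\|^2}{\|f\|^2}
=\frac4{n(n+2)}\cdot
\frac{\int_0^\infty|th'(t)|^2\,t^{n-1}\,dt}{\int_0^\infty|h(t)|^2\,t^{n-1}\,dt}.
\]
Take $h(t)=t^{-n/2}\psi(\varepsilon\log t)$, where $\psi\neq0$ is a fixed smooth
function with compact support. The last quotient tends to $n^2/4$ as
$\varepsilon\to0$. Summing over the $n(n-1)$ generators, we get
\[
\lambda_1(n)\leq\frac{n^2(n-1)}{n+2}\,(\log\varphi)^2 .
\]
Since $(\log\varphi)^2<0.232$, the right side is less than $0.84$ for $n=3$ and
less than $1.86$ for $n=4$.
\end{proof}

\end{document}
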